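\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=26truemm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
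\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\RG}{\mathbf{R}\Gamma}

\begin{document}

\title{Gross' factorization formula for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$p$-adic $L$-functions, Artin formalism, exceptional zeros, Hilbert modular forms}
\subjclass[2020]{11R23; 11F41, 11F67}

\begin{abstract}
Let $K$ be a CM field with maximal totally real subfield $F$, and let $p$ be an odd prime which is ordinary for $K$. Assuming only that $K\not\subset F(\mu_p)$, we prove that the restriction of Katz' $p$-adic $L$-function to the totally even characters of $F$ is a product of two Deligne--Ribet $p$-adic $L$-functions. This extends Gross' theorem for imaginary quadratic fields and answers a question of B\"uy\"ukboduk and Sakamoto. The proof uses neither Stark units nor Leopoldt's conjecture. It rests on a group-ring-valued class number formula, whose regulator can be made non-zero by a choice of auxiliary primes. We deduce exceptional zero formulae of arbitrary order, and Dasgupta's factorization for CM families of Hilbert modular forms.
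\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be an odd prime, and identify $\bC$ with $\bC_p$. Let $K$ be a CM field, $F$ its maximal totally real subfield and $\epsilon$ the quadratic character of $K/F$. Our standing hypothesis is:
\begin{enumerate}
\item[{\bf (ord)}] all $p$-adic primes of $F$ split in $K$.
\end{enumerate}
Fix a $p$-ordinary CM type $\Sigma$. To these data Katz \cite{Katz} and Hida--Tilouine \cite{HT} attach a $p$-adic $L$-function. We write $L_\Sigma(s,\xi)$ for its restriction to the cyclotomic line through a ray class character $\xi$ of $K$.

If $\xi=\chi_K:=\chi\circ N_{K/F}$, the complex $L$-function of $\xi$ is $L(s,\chi)L(s,\chi\epsilon)$. One expects $L_\Sigma(s,\chi_K)$ to factor accordingly. This cannot be checked by interpolation, since no point of the cyclotomic line is critical. For $F=\bQ$ the factorization is a theorem of Gross \cite{Gross}, who compared elliptic units with cyclotomic units. For other $F$, the units which his argument would require are conjectural.

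B\"uy\"ukboduk and Sakamoto \cite[Theorem 1.9]{BS} proved the corresponding factorization of \emph{algebraic} $p$-adic $L$-functions for $\chi=1$ and any $F$, extending work of Greenberg \cite{Greenberg}. They asked in \cite[\S4.3]{BS} whether the analytic identity holds, and regarded it as out of reach for $F\neq\bQ$. The purpose of this article is to prove it, for all totally even $\chi$.

\subsection{Synopsis of results}
We write $L_p(s,\varphi)$ for the Deligne--Ribet $p$-adic $L$-function \cite{DR} of a totally even character $\varphi$. We put $\zeta_p(s)=L_p(s,1)$ and let $\omega_F$ be the Teichm\"uller character.

\subsubsection{The factorization formula}
For a ray class character $\chi$ of $F$ of conductor $\ff_\chi$, let $N_\chi$ be the prime-to-$p$ part of $D_F\cdot N\ff_\chi$, where $D_F$ is the discriminant of $F$. Put $\varepsilon^{(p)}(\chi)=\prod_{v\nmid p\infty}\varepsilon(\chi_v,0)$. This is a $p$-adic unit, equal to $\sqrt{N_1}$ when $\chi=1$. Katz' function is normalized as in \eqref{eq:katz} below.

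\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
Suppose that $K\not\subset F(\mu_p)$. For every totally even ray class character $\chi$ of $F$,
\[
L_\Sigma(s,\chi_K)=\varepsilon^{(p)}(\chi)\,\langle N_\chi\rangle^{-s}\cdot L_p(1-s,\chi^{-1})\,L_p(s,\chi\epsilon\omega_F).
\]
\end{theorem}

\begin{remark}
There is no condition on the order or the conductor of $\chi$. Since $(\chi\epsilon)_K=\chi_K$, totally odd characters are covered as well. The hypothesis $K\not\subset F(\mu_p)$ follows from {\bf (ord)} if $p$ is unramified in $F$. It is needed only to evaluate a constant: without it we prove the formula up to a factor independent of $s$ and $\chi$ (Theorem~\ref{thm:constant}), which we do not determine.
\end{remark}

\subsubsection{Exceptional zeros}
Put $e=\#\{\fp\mid p:\chi(\fp)=1\}$, and let $\mathscr R_p(\chi\epsilon)$ be Gross' regulator, normalized as in \cite{DKV}. We combine Theorem~\ref{thm:intro} with the Gross--Stark formula of Dasgupta, Kakde and Ventullo \cite{DKV} and with Colmez' residue formula \cite{Colmez}.

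\begin{corollary}\label{cor:zeros}
Keep the hypotheses of Theorem~\ref{thm:intro}.
\begin{enumerate}
\item[i)] The function $L_\Sigma(s,\chi_K)$ is not identically zero, and it does not depend on $\Sigma$.
\item[ii)] If $\chi\neq1$, then
\[
L_\Sigma(s,\chi_K)=\varepsilon^{(p)}(\chi)L_p(1,\chi^{-1})\,\mathscr R_p(\chi\epsilon)L(0,\chi\epsilon)\prod_{\fp\mid p,\ \chi(\fp)\neq1}(1-\chi(\fp))\cdot s^e+O(s^{e+1}).
\]
\item[iii)] If $\chi=1$, then $\mathrm{ord}_{s=0}L_\Sigma(s,1)\geq e-1$. Equality holds if and only if Leopoldt's conjecture is true for $F$ and $\mathscr R_p(\epsilon)\ne0$.
\end{enumerate}
\end{corollary}

The algebraic counterpart of (iii) is in \cite[\S5.2]{BS}. For general $\xi$, a leading term formula is derived in \cite{BS2} from the Rubin--Stark conjecture and further conjectures. Betina and Hsieh \cite{BH} compute the first derivative for anticyclotomic $\xi$, under the Leopoldt and $\Sigma$-Leopoldt conjectures.

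\subsubsection{Rankin--Selberg $p$-adic $L$-functions}
Let $\widetilde{\mathscr D}^{\rm Hida}(\kappa,s)$ be the regularized Rankin--Selberg $p$-adic $L$-function of a nearly ordinary CM family with itself. We use the notation of \cite[\S4.3]{BS}. Hida and Tilouine \cite[Theorem 8.1]{HT} express this function through two Katz functions, one of which is $L_\Sigma(s,1)$. Theorem~\ref{thm:intro} therefore gives the second identity conjectured in \cite{BS}, which is Dasgupta's factorization \cite{Dasgupta} for these families.

\begin{corollary}
If $K\not\subset F(\mu_p)$, then in the setting of \cite[\S4.3]{BS},
\[
\widetilde{\mathscr D}^{\rm Hida}(\kappa,s)=ab^s\cdot\zeta_p(1-s)\cdot\mathfrak F(\kappa,\kappa+s)\,L_p(s,\epsilon\omega_F)\,L^{\rm Katz}_{p,\psi^{\rm ad}}(\widehat\lambda_\kappa^{\rm ad}\chi_{\rm cyc}^s).
\]
Here $a$ and $b$ are non-zero constants which account for the normalization of Katz' measure.
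\end{corollary}

\subsubsection{A group-ring-valued class number formula, and the method}
Let $\lambda_k$ be an unramified Hecke character of $K$ of infinity type $k\Sigma$, where $k\to0$ $p$-adically. A suitable product of two Eisenstein series has constant term equal to a product of two Deligne--Ribet values. Its Petersson product with the CM form of $\lambda_k$ is $L(0,\lambda_k)L(0,\lambda_k\chi_K)$. Using two characters $\chi$, we form a cuspidal linear combination. We then show that Petersson products of cusp forms with this CM form are $p$-adically bounded. If Leopoldt's conjecture holds, the normalized value $L(0,\lambda_k)$ is unbounded, so its cofactor tends to zero. This is the factorization up to a constant.

If Leopoldt's conjecture fails, there is no pole to exploit. We then twist $\lambda_k$ by a group-ring-valued character $\mu$ ramified at $r$ auxiliary primes. The Petersson product of our cusp form lies in the $r$-th power of the augmentation ideal (Proposition~\ref{prop:cusp}). On the other hand, Theorem~\ref{thm:cnf} shows that $L(0,\lambda_k\mu)$ has a term of degree $r-1$. This term is a class number times a determinant of $p$-adic logarithms and tame symbols. Chebotarev's theorem makes the determinant non-zero, so the cofactor again vanishes. The same class number formula, together with Brauer induction, reduces the value of the constant to the case $F=\bQ$.

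Several ingredients are borrowed. The equivariant coherent classes of \S\ref{sec:cnf} are $S$-arithmetic variants of those of Kings and Sprang \cite{KS}. The cocycles of \S\ref{subsec:spiess}, and their use in detecting exceptional zeros, are due to Spie{\ss} \cite{Spiess}; see also \cite{DS}. The shape of Theorem~\ref{thm:cnf} is modelled on \cite{Colmez} and \cite{Gross2}. The auxiliary primes are chosen in the manner of Kolyvagin and Taylor--Wiles. Ventullo \cite{Ventullo} earlier removed Leopoldt's conjecture from the proof of the rank one Gross--Stark conjecture, by different means.

\subsection{Notation and set up}
Let $\cO$ be the valuation ring of $\bC_p$. Put $d=[F:\bQ]$ and let $\delta$ be the Leopoldt defect of $F$. We identify $\Sigma$ with the set of embeddings of $F$ and write $x^\Sigma=\prod_{\sigma\in\Sigma}\sigma(x)$. The primes of $K$ induced by $\Sigma$ form the set $\Sigma_p$, and $K_\Sigma:=\prod_{w\in\Sigma_p}K_w=F\otimes\bQ_p$. The ad\`eles of $F$ are denoted by $\bA$.

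Hecke characters are id\`ele class characters. An algebraic one is identified with the $p$-adic character having the same values on ideals prime to $p$. From now on $L^T(\xi)$ is the value at $s=0$ of the $L$-series of $\xi$, with the Euler factors at (or above) $T$ removed. Thus $L(|\cdot|^s)=\zeta_F(s)$. Local factors are taken for the standard additive character $\psi_0$, which is $e^{2\pi ix}$ at the real places, and for self-dual measures. We put $\gamma(\chi_v)=\varepsilon(\chi_v,0)L(\chi_v^{-1},1)/L(\chi_v,0)$. The words even and odd mean totally even and totally odd.

Choose an even integer $k_0>0$ with $(x^\Sigma)^{k_0}=1$ for all $x\in\cO_K^\times$, and an unramified Hecke character $\lambda_{k_0}$ of $K$ with infinite component $(x^\Sigma)^{k_0}$. Put $\lambda_k=\lambda_{k_0}^{k/k_0}$. The expressions \emph{for large $k$} and $\lim_k$ refer to the sequence $k=k_0\cdot i!$. Along it, $\lambda_k(\fa)\to1$ for every ideal $\fa$ prime to $\Sigma_p$.

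\section{$p$-adic $L$-functions and group rings}
This section fixes normalizations and introduces two tools which are used in all later sections.

\subsection{Normalizations}
Let $A/\cO$ be the abelian scheme with $A(\bC)=\bC^\Sigma/\cO_K$. It is ordinary, and we fix an $\cO_F$-linear isomorphism $\widehat A\cong\widehat{\bG}_m\otimes\cO_F$. On Lie algebras this is a map $(z_\sigma)\mapsto(\Omega_\sigma z_\sigma)$. Put $\Omega=\prod_\sigma\Omega_\sigma$ and $\Pi=(2\pi i)^d/\Omega$. Thus $\Omega$ is the quotient of a complex period by a $p$-adic one. For $m\geq1$ and a character $\chi$ of $(F\otimes\bQ_p)^\times$, set
\[
e_m(\chi)=\Bigl(\frac{2\,\Gamma(m)}{(2\pi i)^m}\Bigr)^d\prod_{\fp\mid p}\gamma(\chi_\fp)^{-1}.
\]

Let $T$ be a finite set of primes of $K$ not dividing $p$. By \cite{Katz} and \cite[Theorem II]{HT}, there is a measure $\cL^T_\Sigma$, with denominators bounded independently of $T$, such that
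\begin{equation}\label{eq:katz}
\cL_\Sigma^T(\xi)=2^d\,\Pi^k\,e_{k+j}(\xi|_{K_\Sigma^\times})\,L^{T\cup\{p\}}(\xi)
\end{equation}
whenever $\xi$ is unramified outside $T$ and $p$, and $\xi_\infty(x)=(x^\Sigma)^k|x|^j$ with $j\leq0<k+j$. It differs from the measure of \cite{HT} by a constant and a group-like element, once a power of the different is absorbed into the period.

Let $S$ be a finite set of primes of $F$ not dividing $p$. By \cite{DR} there are pseudo-measures such that, for $\chi_0$ of finite order and unramified outside $S$ and $p$,
\begin{align*}
\cL_F^S(\chi)&=L^{S\cup\{p\}}(\chi)&&\text{if $\chi=\chi_0|\cdot|^j$ is odd and $j\le0$},\\
\check\cL_F^S(\chi)&=e_m(\chi)\,L^{S\cup\{p\}}(\chi)&&\text{if $\chi=\chi_0|\cdot|^m$ is even and $m\geq2$}.
\end{align*}
Parity refers here to the $p$-adic character. For an ideal $\fc$ prime to $S$ and $p$, both $(1-\chi(\fc)N\fc)\cL_F^S(\chi)$ and $(1-\chi(\fc))\check\cL^S_F(\chi)$ are $\cO$-valued measures. The statement for $\check\cL_F^S$ follows from Tate's functional equation, because the Deligne--Ribet congruences hold for arbitrary integral test functions, and Fourier transform away from $p$ preserves integrality.

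Euler factors away from $p$ are non-zero analytic functions on each component of the character space. We may therefore remove or restore them at will, and the superscript records which ones are removed. With none removed, the functional equation reads
\begin{equation}\label{eq:fe}
\check\cL_F(\chi)=\varepsilon^{(p)}(\chi)\,\cL_F(\chi^{-1}|\cdot|).
\end{equation}
The functions of the introduction are $L_\Sigma(s,\xi)=\cL_\Sigma(\xi\langle N\rangle^{-s})$ and $L_p(s,\varphi)=\cL_F(\varphi\omega_F^{-1}\langle N\rangle^{-s})$.

\begin{definition}
For $\xi$ of finite order and unramified at $p$, put
\[
\Theta_k^T(\xi)=D_F^{k-1/2}\,\Gamma(k)^d\,\Omega^{-k}\,L^T(\lambda_k\xi).
\]
\end{definition}
No Euler factor at $p$ is removed here. By \eqref{eq:katz},
\begin{equation}\label{eq:improved}
\cL^T_\Sigma(\lambda_k\xi)=u_k(\xi)\,\Theta^T_k(\xi),\qquad \lim_k u_k(\xi)=C_F\,\xi(\mathfrak d_\Sigma)^{-1}\prod_{w\in\Sigma_p}(1-\xi(\bar w)),
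\end{equation}
where $C_F\neq0$ depends only on $F$ and $\mathfrak d_\Sigma$ is the $\Sigma_p$-part of the different.

\subsection{Families of auxiliary primes}\label{subsec:families}
A \emph{tame datum} $(\fQ,\mu)$ consists of a set $\fQ=\{\fq_1,\dots,\fq_r\}$ of primes of $K$ not dividing $p$, and an id\`ele class character $\mu$, unramified outside $\fQ$, with values in a finite abelian $p$-group $G$. We regard $\mu$ as a character with values in $\cO[G]^\times$, so that $\Theta_k^\fQ(\mu)\in\bC_p[G]$. The augmentation ideal of $\cO[G]$ is denoted by $I$.

A \emph{family} is a sequence of tame data $(\fQ_n,\mu_n)$ with $r$ fixed and $G=G_n=(\bZ/p^n)^t$. Fix a non-principal ultrafilter on the indices $n$. Let $\cO^*$ be the ring of sequences in $\cO$, modulo those tending to zero along the ultrafilter. It is a domain containing $\cO$.

Write an element of $\cO[G_n]$ as a polynomial in $x_i=g_i-1$, where the $g_i$ are the standard generators. The coefficient of a given monomial is well defined modulo $p^{n-O(1)}$. So a sequence of elements of $\bC_p[G_n]$ with bounded denominators has a \emph{limit} in $\cO^*[[x_1,\dots,x_t]][1/p]$, and taking limits is a ring homomorphism. When the elements depend on $k$, we choose $k=k(n)$ large after $(\fQ_n,\mu_n)$ has been chosen.

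\subsection{Spie{\ss}' cocycles}\label{subsec:spiess}
Let $\Lambda$ be a commutative ring and $\lambda=\prod_i\lambda_i:K_\fQ^\times\to\Lambda^\times$ a smooth character, where $K_\fQ=\prod_i K_{\fq_i}$. Let $J$ be the ideal generated by all $\lambda(t)-1$. Write $\cS$ for the group of $\bZ$-valued Schwartz functions on $K_\fQ$, and $\cS_0$ for those vanishing at $0$. We let $K_\fQ^\times$ act on $\Lambda$-valued functions by $(t\phi)(x)=\lambda(t)\phi(tx)$.

Let $1_i$ be the characteristic function of $\cO_{K_{\fq_i}}$, and define
\[
z_i(t)=(t-1)(\lambda_i^{-1}1_i)\quad(t\in K_{\fq_i}^\times),\qquad z=z_1\cup\dots\cup z_r.
\]
Each $z_i(t)$ has compact support in $K_{\fq_i}^\times$. The cocycle $z$ is inflated from $K_\fQ^\times/\cO_\fQ^\times=\bZ^r$, and its value on the fundamental class of $\bZ^r$ is $\pm\lambda^{-1}1_{\cO_\fQ^\times}$.

\begin{lemma}\label{lem:spiess}
Suppose $r\geq1$.
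\begin{enumerate}
\item[i)] In $\cS\otimes\Lambda$, the cocycle $z$ is cohomologous to one with values in $\cS\otimes J^r$.
\item[ii)] The class of $z$ in $H^r(K_\fQ^\times,\cS_0\otimes\Lambda/J^r)$ is the image of $(1-\lambda_2)\cup\dots\cup(1-\lambda_r)$ under the connecting map of $0\to\cS_0\to\cS\to\bZ\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The cocycle $y_i=z_i-\partial1_i$ vanishes modulo $J$, and $y_i(t)(0)=1-\lambda_i(t)$. This gives (i). As $z_1$ vanishes at $0$, the cocycle $z$ is cohomologous in $\cS_0\otimes\Lambda$ to
\[
z_1\cup y_2\cup\dots\cup y_r=y_1\cup\dots\cup y_r+\partial(1_1\cup y_2\cup\dots\cup y_r).
\]
The first term vanishes modulo $J^r$. The second represents the image described in (ii).
\end{proof}

\section{A group-ring-valued class number formula}\label{sec:cnf}
We now compute $\Theta_k^\fQ(\mu)$ modulo $I^r$, and show that the result can be made non-zero.

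Let $(\fQ,\mu)$ be a tame datum with $r\geq1$, and let $h_\fQ$ be the class number of the ring $\cO_{K,\fQ}$ of $\fQ$-integers. Let $\cE\subset\cO_{K,\fQ}^\times$ be a torsion-free subgroup of finite index such that $x^\Sigma=1$ on $\cE_0:=\cE\cap\cO_K^\times$. Order $\Sigma$, and choose a basis $\gamma_1,\dots,\gamma_{d+r-1}$ of $\cE$ for which
\[
R_\infty=\det\bigl(\log|\gamma_i|_\sigma\ \big|\ \log|\gamma_i|_{\fq_j}\bigr)_{\sigma\in\Sigma,\ 2\le j\le r}
\]
is positive. Put
\[
R_\mu=\det\bigl(\log_p\sigma(\gamma_i)\ \big|\ \mu_{\fq_j}(\gamma_i)-1\bigr)_{\sigma\in\Sigma,\ 2\le j\le r},\qquad \kappa_F=D_F^{-1/2}\prod_{\fp\mid p}(1-N\fp^{-1}).
\]
In this section $\pm$ denotes a sign which depends only on $d$ and $r$. These signs come from the conventions for cones, cup products and orientations.

\begin{theorem}\label{thm:cnf}
Let $n\geq1$. For large $k$, the element $[\cO_{K,\fQ}^\times:\cE]\,\Theta_k^\fQ(\mu)$ lies in $\cO[G]$, and
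\[
[\cO_{K,\fQ}^\times:\cE]\,\Theta_k^\fQ(\mu)\equiv\pm h_\fQ\,\kappa_F\,R_\mu\pmod{I^r+p^n\cO[G]}.
\]
\end{theorem}

For a family, we take $\cE$ of bounded index and put $\cR=R_\mu/R_\infty$. Let $\zeta^*_{K,\fQ}$ be the leading coefficient at $s=0$ of the zeta function of $\cO_{K,\fQ}$. Dirichlet's class number formula then gives the following restatement.

\begin{corollary}\label{cor:cnf}
The limit of $\Theta_k^{\fQ_n}(\mu_n)$ has no terms of degree less than $r-1$. Its term of degree $r-1$ is that of $\pm\kappa_F\lim_n\zeta^*_{K,\fQ_n}\cR$.
\end{corollary}

\subsection{A local class}
Let $V=\mathfrak d_F^{-1}\otimes\bZ_p$ be the character group of $\widehat\bG_m\otimes\cO_F$, and put $U=(\cO_F\otimes\bZ_p)^\times$. Over a coefficient ring $R$, the ring of functions on this formal group is the ring $\cM=R[[V]]$ of measures on $V$. Evaluation at the origin is the total mass.

Choose a basis $e_i$ of $\cO_F$ with $\det(\sigma e_i)=D_F^{1/2}$. Let $v_i$ be the dual basis of $V$ and put $t_i=[v_i]-1$. Let $\cP=H^d_{(t_1,\dots,t_d)}(\cM)$ be the local cohomology at the origin, and let $\beta\in\cP$ be the class of $1/(t_1\cdots t_d)$. The invariant differential operator
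\[
\sD=D_F\,\Omega^{-1}\prod_\sigma\frac{\partial}{\partial z_\sigma}
\]
multiplies measures by the integral form $\nu(v)=D_FN_{F/\bQ}(v)$. Over $\bC$ we have
\begin{equation}\label{eq:polar}
\sD^{k-1}\beta=(-1)^{d(k-1)}D_F^{k-1/2}\,\Gamma(k)^d\,\Omega^{-k}\prod_\sigma z_\sigma^{-k}.
\end{equation}

Suppose $p^nR=0$. For large $k$, the function $\nu^k$ is the characteristic function of the set $V^\times$ of generators of $V$, and $\sD^{k-1}\beta$ is $U$-invariant. The composite
\[
R\xrightarrow{\ \sD^{k-1}\beta\ }\cP=\RG_{(t_1,\dots,t_d)}(\cM)[d]\longrightarrow\cM[d]\longrightarrow R[d]
\]
then defines a class $\fr\in H^d(U,R)$. Here and below, groups are regarded as discrete.

\begin{lemma}\label{lem:local}
For $u_1,\dots,u_d\in U$, the number $\kappa_F\det(\log_p\sigma u_i)$ lies in $\bZ_p$, and its image in $R$ is $\pm\fr(u_1\wedge\dots\wedge u_d)$.
\end{lemma}
\begin{proof}
We may take $R=\bZ/p^n$. As $n$ varies, $\fr$ defines an alternating form $U^d\to\bZ_p$. Such a form is a multiple of $\det(\log_p\sigma u_i)$, and we must find the multiple.

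Let $v\in V$ act on $\cM$ through multiplication by $[v]$. This action fixes $\beta$. Hence $\beta$ defines a class $\theta\in H^d(V\rtimes U,\cM\otimes\wedge^dV)$, and $\fr=\int_{V^\times}\nu^{-1}\,d\theta|_U$. The restriction of $\theta$ to $\bigoplus\bZ v_i$ is the class of the Koszul complex on $t_1,\dots,t_d$, which has total mass $\pm1$.

Let $\theta_m\in H^d(p^mV\rtimes U,R\otimes\wedge^dV)$ be the mass of $p^mV$. By Shapiro's lemma, its restriction to $p^mV$ sends $p^mv_1\wedge\dots\wedge p^mv_d$ to $\pm v_1\wedge\dots\wedge v_d$. Let $\tau$ be the $V$-valued cocycle $(v,u)\mapsto p^{-m}v$. Then $d!\,\theta_m\mp\tau^{\cup d}$ restricts to zero on $p^mV$. The element $1+p$ of $U$ acts on $H^{d-i}(p^mV,R\otimes\wedge^dV)$ as $(1+p)^i$. So the Hochschild--Serre spectral sequence shows that $d!\,\theta_m\mp\tau^{\cup d}$ is killed by $\prod_{i=1}^d((1+p)^i-1)$.

Now take $u_i=1+p^me_i$, and let $U_m$ be the subgroup of $U$ of elements congruent to $1$ modulo $p^m$. Since $U$ is abelian and permutes the cosets $v+p^mV\subset V^\times$ transitively, all these cosets contribute the same amount $c_m\in\bZ_p$ to $\fr(u_1\wedge\dots\wedge u_d)$. The mass of $v+p^mV$ is the pullback of $\theta_m$ along $u\mapsto((u-1)v,u)$. Since
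\[
e_1v\wedge\dots\wedge e_dv=\nu(v)\,v_1\wedge\dots\wedge v_d,
\]
the previous paragraph, with $n=m$, gives $c_m\equiv\pm1\pmod{p^{m-O(1)}}$. There are $p^{md}\prod_\fp(1-N\fp^{-1})$ cosets, and $p^{-md}\det(\log_p\sigma u_i)\to D_F^{1/2}$. The lemma follows on letting $m\to\infty$.
\end{proof}

\subsection{An $S$-arithmetic Eisenstein class}
Fix an ideal $\fa$ of $K$ prime to $p$ and $\fQ$. For an $\cE_0$-invariant $\phi\in\cS_0$, put
\[
Z_{k,\fa}(\phi)=D_F^{k-1/2}\,\Gamma(k)^d\,\Omega^{-k}\sum_{x\in\fa\cO_{K,\fQ}/\cE_0}\phi(x)\,(x^\Sigma)^{-k}.
\]
We pull $\fr$ back to $\cE$ along $\cE\to\cO_{K_\Sigma}^\times=U$. The fundamental classes $[\cE_0]$ and $[\cE]$ are oriented by the archimedean regulators.

\begin{proposition}\label{prop:eis}
For large $k$ we have $Z_{k,\fa}(\phi)\in\cO$. For $R=\cO/p^n$ there is a class $\fe\in H^{d-1}(\cE,\Hom(\cS_0,R))$ with the following properties.
\begin{enumerate}
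\item[i)] The connecting map of $0\to\cS_0\to\cS\to\bZ\to0$ sends $\fe$ to $\pm\fr\in H^d(\cE,R)$.
\item[ii)] For $\phi$ as above and large $k$, we have $\langle\fe(\phi),[\cE_0]\rangle=\pm Z_{k,\fa}(\phi)$ in $R$.
\end{enumerate}
\end{proposition}
\begin{proof}
For the moment let $R$ be $\cO$, $\cO/p^n$ or $\bC$. Consider the abelian schemes over $R$ attached to $\bC^\Sigma/\fa\mathfrak b$, where $\mathfrak b$ runs over the ideals supported on $\fQ$. The transition maps are finite \'etale. Let $\widetilde A$ be the inverse limit. The group $\cE$ acts on it, and its formal completion at the origin is $\widehat A$.

The kernels of the projections from $\widetilde A$ form a family of supports, whose union is the set of sections $K_\fQ$. The cohomology of $\cO_{\widetilde A}$ with these supports is $\cS\otimes\cP[-d]$. We obtain a commutative square of complexes of $\cE$-modules
\[
\begin{array}{ccc}
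\cS\otimes\cP[-d]&\longrightarrow&\RG(\widetilde A,\cO_{\widetilde A})\\
\downarrow&&\downarrow\\
\cP[-d]&\longrightarrow&\cM,
\end{array}
\]
whose left arrow is evaluation at $0$. Let $C$ be the mapping fibre of the right arrow. The square induces a morphism $\cS_0\otimes\cP[-d]\to C$.

Translations act trivially on the cohomology of the structure sheaf of an abelian scheme. Hence $\sD$ kills every $H^i(\widetilde A,\cO_{\widetilde A})$. If $R=\cO/p^n$ and $k$ is large, then $\sD^k$ is an idempotent commuting with $\cE$, as one checks on $\cM$. Its image on $\RG(\widetilde A,\cO_{\widetilde A})$ is acyclic, so its image on $C$ is $\sD^k\cM[-1]$. We define $\fe$ as the composite
\[
\cS_0\xrightarrow{\ \otimes\,\sD^{k-1}\beta\ }\cS_0\otimes\sD^k\cP\longrightarrow\sD^k\cM[d-1]\longrightarrow R[d-1].
\]
Property (i) follows from the morphism of exact triangles defined by the square.

For (ii), let $R$ again be any of the three rings. The operator $\sD$ commutes with $\cE_0$. The kernel and cokernel of
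\[
\iota:H^{d-1}(\cE_0,\cM)\longrightarrow H^d(\cE_0,C)
\]
are subquotients of the equivariant cohomology of $\cO_{\widetilde A}$, so $\sD^{d+1}$ kills them. There are therefore classes $b_j\in H^{d-1}(\cE_0,\cM)$, for all integers $j\gg0$, such that $\sD b_j=b_{j+1}$ and $\iota(b_j)$ is the image of $\phi\otimes\sD^{j-1}\beta$. Two such sequences eventually agree, so their formation commutes with change of $R$. Over $\cO/p^n$, the value of $b_k$ at the origin is $\pm\fe(\phi)$. It remains to compute $b_k$ over $\bC$.

Let $\mathcal Y=\bR_{>0}^\Sigma/\bR_{>0}$, on which $u\in\cE_0$ acts by $(y_\sigma)\mapsto(|\sigma u|^{-2}y_\sigma)$. Equivariant analytic coherent cohomology is computed by invariant forms on the product with $\mathcal Y$, with differential $\bar\partial+d_y$. Put $w_\sigma=y_\sigma\bar z_\sigma$ and
\[
\eta_j=\int_{\bR_{>0}}\ \bigwedge_\sigma e^{-z_\sigma w_\sigma}w_\sigma^{j-1}dw_\sigma,
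\]
the integral being along the fibres of $\bR^\Sigma_{>0}\to\mathcal Y$. This is a closed invariant form of degree $d-1$ on $(\bC^\Sigma\smallsetminus0)\times\mathcal Y$. The operator $\prod_\sigma\partial/\partial z_\sigma$ sends $\eta_j$ to $(-1)^d\eta_{j+1}$. At $y=1$, the form $\eta_1$ is the Bochner--Martinelli kernel, which represents $\pm\prod z_\sigma^{-1}$. So the residue of $\eta_j$ is $\pm\Gamma(j)^d\prod z_\sigma^{-j}$.

For $j\gg0$ the sum $\sum_{x\in\fa\cO_{K,\fQ}}\phi(x)\eta_j(z-x)$ converges absolutely. By \eqref{eq:polar} and GAGA, its germ at the origin, multiplied by $D_F^{j-1/2}\Omega^{-j}$, represents $\pm(-1)^{dj}b_j$. Set $z=0$ and integrate over $\mathcal Y/\cE_0$. After unfolding, the orbit of $x$ contributes $\Gamma(j)^d((-x)^\Sigma)^{-j}$. This proves (ii). It also proves integrality, since $b_k$ is defined over $\cO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cnf}]
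Let $\mathcal F\subset K_\fQ^\times$ be a union of cosets of $\cO_\fQ^\times$ which is a fundamental domain for $\cE/\cE_0$. Sorting ideals by their class in $\mathrm{Pic}(\cO_{K,\fQ})$, we get
\[
[\cO_{K,\fQ}^\times:\cE]\,\Theta_k^\fQ(\mu)=\sum_{[\fa]}(\lambda_k\mu)(\fa)^{-1}\,Z_{k,\fa}\bigl((\lambda_k\mu)^{-1}1_{\mathcal F}\bigr).
\]
This is integral by Proposition~\ref{prop:eis}. Modulo $p^n$ we may replace $\lambda_k$ by $1$ on the right.

Apply \S\ref{subsec:spiess} to $\lambda=\mu|_{K_\fQ^\times}$, which is trivial on $\cE$. The value of $z$ on the fundamental class of the sublattice $\cE/\cE_0\subset\bZ^r$ is the class of $\pm\mu^{-1}1_{\mathcal F}$. Hence
\[
Z_{k,\fa}(\mu^{-1}1_{\mathcal F})\equiv\pm\langle\fe\cup z,[\cE]\rangle\pmod{p^n}.
\]
By Lemma~\ref{lem:spiess}(ii) and Proposition~\ref{prop:eis}(i), this is congruent modulo $I^r$ to
\[
\pm\langle\fr\cup(\mu_{\fq_2}-1)\cup\dots\cup(\mu_{\fq_r}-1),[\cE]\rangle.
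\]
Lemma~\ref{lem:local} identifies the last expression with $\pm\kappa_FR_\mu$. It lies in $I^{r-1}$, so the factors $\mu(\fa)^{-1}$ may be dropped.
\end{proof}

\subsection{Non-vanishing of the regulator}\label{subsec:cheb}
Let $L$ be a number field and $L_{\mathfrak P}$ a product of some of its $p$-adic completions. Put $\mathfrak X=L_{\mathfrak P}/\log_p(\cO_L^\times\otimes\bQ_p)$. Class field theory and Kummer theory give homomorphisms with open image
\[
x:G_L\to\mathfrak X,\qquad\ell:G_{L(\mu_{p^\infty})}\to\Hom(\cO_L^\times,\bZ_p).
\]
If $\fq^h=(\pi_\fq)$, then $x(\mathrm{Frob}_\fq)=h^{-1}\log_p\pi_\fq$.

Suppose that $x(G_{L(\mu_{p^\infty})})$ is open in a quotient $\mathfrak X'$ of $\mathfrak X$. Then
\begin{equation}\label{eq:open}
(x,\ell):G_{L(\mu_{p^\infty})}\to\mathfrak X'\times\Hom(\cO_L^\times,\bZ_p)\quad\text{has open image.}
\end{equation}
Indeed, $G_L$ acts trivially on the first factor, and through the cyclotomic character on the second.

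\begin{proposition}\label{prop:family}
Let $H/K$ be a finite abelian extension and $g\in G_{K(\mu_{p^\infty})}$. Suppose that $\delta>0$ or $p\nmid[H:K]$. There is a family $(\fQ_n,\mu_n)$ with $r=\delta+1$ and $t=1$ such that:
\begin{enumerate}
\item[i)] the primes in $\fQ_n$ have degree one and Frobenius $g$ in $H$, and their residue characteristics are distinct, congruent to $1$ modulo $p^n$, and as large as we wish;
\item[ii)] the images under $\mu_n$ of their inertia groups have bounded index in $G_n$;
\item[iii)] the limit of $\Theta_k^{\fQ_n}(\mu_n)$ vanishes to order exactly $r-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $L_{\mathfrak P}=K_\Sigma$, so that $\dim\mathfrak X=r$. Statement \eqref{eq:open} holds with $\mathfrak X'=\mathfrak X$, because $K(\mu_{p^\infty})$ is infinitely ramified at the $p$-adic primes outside $\Sigma_p$. The kernel $\mathcal N$ of $\log_p:\cO_K^\times\otimes\bQ_p\to K_\Sigma$ has dimension $r-1$.

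The image of the coset $g\,G_{H(\mu_{p^\infty})}$ under $(x,\ell)$ contains a product $W_1\times W_2$ of cosets of open subgroups. Choose a basis $x_1,\dots,x_r$ of $\mathfrak X$ in $W_1$. If $\delta>0$, choose $\ell_2,\dots,\ell_r\in W_2$ restricting to a basis of the dual of $\mathcal N$. For large $s$, the element $\ell_1=\ell_2+p^s(\ell_3+\dots+\ell_r)$ also lies in $W_2$. If $\delta=0$, then $p\nmid[H:K]$, so we may assume $0\in W_2$ and take $\ell_1=0$. In both cases $\sum a_i\ell_i=0$ for some non-zero integers $a_i$.

By Chebotarev's theorem there are primes $\fq_i$ as in (i) such that $x(\mathrm{Frob}_{\fq_i})\to x_i$ as $n\to\infty$, and such that the $p^n$-th power residue symbol $\tilde\ell_i$ at $\fq_i$ agrees with $\ell_i$ on $\cO_K^\times$ modulo $p^n$. The character $\sum a_i\tilde\ell_i$ of $\widehat\cO_K^\times$ is then trivial on $\cO_K^\times$. Let $\mu_n$ be its composite with the $h_K$-th power map on id\`ele classes. This gives (ii).

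Compute $R_\mu$ on a subgroup of bounded index generated by fixed units and the $\pi_{\fq_i}$, and pass to the limit. After a change of basis over $\bQ_p$, the rows belonging to $\mathcal N$ vanish in the logarithmic columns, and form an invertible block in the tame columns. The logarithms of the other rows form a basis of $K_\Sigma$. So the determinant is non-zero, and (iii) follows from Theorem~\ref{thm:cnf}.
\end{proof}

\section{Petersson products with CM forms}
Our goal in this section is Proposition~\ref{prop:cusp}. It says that a Petersson product against a cusp form has one more exceptional zero than $\Theta_k^\fQ(\mu)$ does.

\subsection{Integral Hilbert modular forms}
Fix a totally positive $\sd\in F$ which generates the different at $p$, and put $\psi(x)=\psi_0(x/\sd)$. A form of parallel weight $k$ on $\SL_2(\bA)$ is given on $\SL_2(F_\infty)$ by $f(g_\infty i)j(g_\infty,i)^{-k}$. Unless stated otherwise, it is right invariant under $\SL_2(\cO_F\otimes\bZ_p)$. We call it \emph{integral} if the Fourier coefficients of $f$ lie in $\cO$. \emph{Level $\fn$} refers to the principal congruence subgroup $K(\fn)$, or to a conjugate of it under $\GL_2(\bA_f^p)$. We always take $\fn$ prime to $p$ and divisible by $4$.

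We use the following standard facts \cite{Rapoport,DR,Chai,DP}. At each level the minimal compactification is projective over $\cO$ and carries an ample line bundle $\underline\omega$. The integral forms of weight $k$ are the sections of $\underline\omega^k$. The maps changing the level are finite, and \'etale away from the cusps. The completed local ring at a cusp is the ring of unit-invariant $q$-expansions. Integrality is preserved by $\SL_2(\bA_f^p)$.

Fix $z\in K$, with imaginary part positive at every $\sigma\in\Sigma$, such that $\cO_Fz+\cO_F$ and $\cO_K$ agree at $p$. Evaluation on the corresponding abelian scheme gives
\begin{equation}\label{eq:cmvalue}
\Pi^kf(z)\in\cO\qquad\text{for every integral $f$ of weight $k$.}
\end{equation}
The same holds for forms in two variables, with $\Pi^{2k}f(z,z)$.

Schwartz functions on $\bA_{K,f}$ are always taken to be the characteristic function of the integers at $p$. The Weil representation of $\SL_2(\bA_f^p)$ preserves the $\cO$-valued ones. For such a function $\phi$, put
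\[
\vartheta_\phi(\tau)=\sum_{x\in K}\phi(x)\psi_\infty(x\bar x\tau),\qquad\bar\theta_\phi(\tau)=\sum_{x\in K}\phi(x)(\bar x^\Sigma)^k\psi_\infty(-x\bar x\bar\tau).
\]
The first series is holomorphic of weight one. The second is antiholomorphic of weight $k+1$.

Let $Q$ be a finite set of primes of $F$ not dividing $\fn$, split in $K$, and of norm congruent to $1$ modulo $p$. We also write $Q$ for their product. Put $\Delta_F=(\cO_F/Q)^\times$ and $\Delta=(\cO_K/Q)^\times$, viewed inside the id\`eles through Teichm\"uller lifts. Let $S_k(\fn Q^m)$ be the module of integral cusp forms of weight $k$ and level $\fn Q^m$.

\begin{lemma}\label{lem:geom}
\
\begin{enumerate}
\item[i)] There are finitely many integral series $\vartheta_i=\vartheta_{\phi_i}$ and an integer $c$ with the following property. If the $\vartheta_i$ have level $\fn$, then $p^cS_{k+1}(\fn Q^m)\subset\sum_i\vartheta_iS_k(\fn Q^m)$ for large $k$.
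\item[ii)] Let $\Delta_F$ act through $t\mapsto\diag(t,t^{-1})$. For large $k$, the module $S_{k+1}(\fn Q^m)$ is cohomologically trivial.
\end{enumerate}
In both parts, the meaning of ``large'' may depend on $\fn$, $Q$ and $m\geq1$.
\end{lemma}
\begin{proof}
i) Take for $\phi$ the characteristic function of $N\widehat\cO_K$, with $N\to\infty$ prime to $p$. Then $\vartheta_\phi(\tau)\to1$ for each $\tau$, and the constant term is $1$. The series $\vartheta_\phi$ are permuted by $\SL_2(\cO_{F,(p)})$, which is transitive on cusps. So finitely many of them have no common zero on the generic fibre of a minimal compactification. The ideal sheaf which they generate on the integral model then contains some $p^c$. Multiply this ideal by the direct image of the cuspidal ideal of level $\fn Q^m$, and apply Serre's vanishing theorem.

ii) Let $\Delta_p$ be the Sylow $p$-subgroup of $\Delta_F$. Push the cuspidal ideal forward to the quotient of the compactification by $\Delta_p$. By Serre's vanishing theorem, it suffices to show that the Tate cohomology sheaves of the result vanish. Away from the cusps this holds because $\Delta_p$ acts freely.

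At a cusp, the completed ideal is a product of copies of $\cO$. The factors are indexed by totally positive exponents, modulo squares of units congruent to $1$ modulo $\fn Q^m$. Unipotent elements of $\SL_2(\cO_F/Q^m)$ have order prime to $p$. So a non-trivial element of $\Delta_p$ fixing the cusp multiplies exponents by $u^2$, where the unit $u$ is congruent to $1$ modulo $\fn$ but not modulo $\fn Q^m$. The stabilizer therefore permutes the factors freely, as required.
\end{proof}

\subsection{Integrality}
We normalize Haar measures independently of all levels. With $y=\prod_\sigma\mathrm{Im}\,\tau_\sigma$, put
\[
(f,\phi)=\Pi^{2k}\int_{\SL_2(F)\backslash\SL_2(\bA)}f\,\bar\theta_\phi\,y^{k+1}.
\]

\begin{proposition}\label{prop:integral}
There is a constant $C$, depending on $\fn$ but not on $Q$ or $m$, with the following property. For large $k$, for $f\in S_{k+1}(\fn Q^m)$ and for $\cO$-valued $\phi$ of level $\fn Q^m$, we have $|\Delta_F|\,(f,\phi)\in p^{-C}\cO$.
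\end{proposition}
\begin{proof}
We use the theta correspondence for $(M_2(F),\det)$; see \cite{Shimizu}. For $v=\left(\begin{smallmatrix}v_1&v_2\\v_3&v_4\end{smallmatrix}\right)$ and $z_j=x_j+iy_j$, put
\[
l(v)=l(v;z_1,z_2)=v_1z_1+v_2+v_3z_1z_2+v_4z_2.
\]
Let $\Phi$ be a Schwartz function on $M_2(\bA_f)$ which is the characteristic function of the integral matrices at $p$. The theta kernel is
\[
\sum_{v\in M_2(F)}\Phi(v)\,\psi_\infty(-\tau\det v)\prod_\sigma\Bigl(\frac{\overline{l(v)}}{4y_1y_2}\Bigr)^k\,\mathrm{Im}\,\tau\cdot\exp\Bigl(-\frac{\pi\,\mathrm{Im}\,\tau\,|l(v)|^2}{\sd\,y_1y_2}\Bigr).
\]
Integrate it against $g(\tau)y^k$, where $g$ is a cusp form of weight $k$. The result $\mathrm{Lift}(g,\Phi)$ has weight $(k,k)$ in $(z_1,z_2)$, and level prime to $p$.

We claim that $\sum_i\mathrm{Lift}(g_i,\Phi_i)$ has Fourier coefficients in $C_0\cO$ whenever $\sum g_i\otimes\Phi_i$ is integral and $\SL_2(\widehat\cO_F)$-invariant. Here $C_0$ depends only on $F$ and the measures.

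To see this, apply Poisson summation in $v_2$. Write $\widehat\Phi(v_1,v_4;v_3,v_2^*)$ for the partial Fourier transform. The group $\SL_2$ acts linearly on the last two variables. The terms with $(v_3,v_2^*)=0$ give the lift of a cusp form to the split orthogonal group in two variables, which is zero. The other terms form one orbit, and we unfold it. At a real place, with $w=v_1z_1+v_4z_2$ and $v_1v_4>0$, the integral over $\mathrm{Im}\,\tau$ leaves
\[
\Gamma(k)\Bigl(\frac{\sd}{4\pi}\Bigr)^k\int_\bR(w+v_2)^{-k}\psi_\infty(-v_2)\,dv_2.
\]
This is $\sd\,(-i/2)^k\psi_\infty(w)$ if $v_1,v_4>0$, and zero otherwise. So the coefficient of $\psi_\infty(v_1z_1+v_4z_2)$ is
\[
C_0\,(-i/2)^{kd}\sum_{t\in\bA_f^\times/\widehat\cO_F^\times}|t|^{-1}\sum_ia_{g_i}(v_1v_4;t)\,\widehat\Phi_i(tv_1,tv_4;0,t^{-1}),
\]
where $a_g(\,\cdot\,;t)$ denotes the Fourier coefficients of the translate of $g$ by $\diag(t,t^{-1})$. The sum is finite, and only those $t$ with $t^{-1}$ integral at $p$ occur. Moving $t$ away from $p$ by an element of $F^\times$ shows that $a_g(\,\cdot\,;t)\in|t|^k\cO$. Since $|t|^{k-1}\in\cO$, the claim follows.

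Now set $z_1=z_2=z$. The map $v\mapsto(l(v;z,z),\,l(v;z,\bar z))/(z-\bar z)$ identifies $M_2(F)$ with $K\oplus K$, and $\det$ with $x\bar x-x'\bar x'$. It matches the standard lattices at $p$, because $z-\bar z$ is a $p$-adic unit. For $\Phi=\phi\otimes\phi'$ the kernel becomes $((z-\bar z)^\Sigma)^{-k}\,y\,\bar\theta_\phi\vartheta_{\phi'}$. Hence $(g\vartheta_{\phi'},\phi)$ is a unit times $\Pi^{2k}\mathrm{Lift}(g,\phi\otimes\phi')(z,z)$.

Apply the claim and \eqref{eq:cmvalue} to the sum of the translates of $g\otimes\Phi$ under $\SL_2(\cO_F/\fn Q^m)$, after enlarging $\fn$ if necessary. The $p$-part of the order of this group is that of $|\Delta_F|$, up to a factor depending on $\fn$. This proves the proposition for $f=g\vartheta_i$. The general case follows from Lemma~\ref{lem:geom}(i).
\end{proof}

\subsection{Exceptional zeros of cuspidal eigenvectors}\label{subsec:cusp}
Let $\bG=\{(g,h)\in\GL_2\times K^\times:\det g=h\bar h\}$, a group over $F$, and let $Z=\{(t,t):t\in F^\times\}$. Put $d_h=(\diag(h\bar h,1),h)$. We extend the Weil representation underlying $\bar\theta_\phi$ to $\bG$ by $(d_h\phi)(x)=|h\bar h|\,\phi(hx)$. The theta series $\bar\theta_\phi(g,h)$ is then automorphic on $\bG$, and $Z(\bA)$ acts on it by $\epsilon|\cdot|$.

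Let $(\fQ,\mu)$ be a tame datum with $r\geq0$, consisting of one prime above each $q\in Q$. Put $\lambda=\lambda_k\mu$. Let $J\subset\cO[G]$ be generated by the elements $\lambda(t)-1$ with $t\in K_\fQ^\times$. Let $\phi_\fQ$ be the Schwartz function equal to $\lambda^{-1}1_{\cO_\fQ^\times}$ at $\fQ$, and to the characteristic function of the integers at all other primes of $K$. For a form $Y$ on $\GL_2(\bA)$ of weight $k+1$ and central character $(\lambda|_F\,\epsilon|\cdot|)^{-1}$, set
\[
\mathscr P(Y)=\Pi^{2k}\int_{Z(\bA)\bG(F)\backslash\bG(\bA)}Y(g)\,\lambda(h)\,\bar\theta_{\phi_\fQ}(g,h)\ \in\bC_p[G].
\]
We call $Y$ integral if all its translates under $\GL_2(\bA_f^p)$ restrict to integral forms on $\SL_2$, with coefficients in $\cO[G]$.

A \emph{distribution vector} is a sequence $(Y_m)_{m\geq1}$ of forms of level $\fn Q^m$ such that $Y_m$ is the average of $Y_{m+1}$ over $K(Q^m)$. The group $\GL_2(F_Q)$ acts on distribution vectors. Averaging preserves integrality, since $K(Q^m)$ has pro-order prime to $p$.

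\begin{proposition}\label{prop:cusp}
Suppose that, for each large $k$, we are given a distribution vector $Y=(Y_m)$ of integral cusp forms as above, with
\begin{equation}\label{eq:eigen}
\diag(y,1)\,Y=|y|^{-1}Y\qquad(y\in F_Q^\times).
\end{equation}
Then $\mathscr P(Y_1)\in p^{-C}J^r$ for large $k$. The constant $C$ depends only on $\fn$, provided that $Q$ avoids a finite set depending on $\fn$.
\end{proposition}
\begin{proof}
We may enlarge $\fn$. Let $\cC_m$ be the module of integral cusp forms on $\bG$ of level $\fn Q^m$, with the same archimedean type and central character as $Y_m(g)\lambda(h)$. Let
\[
\cH_m=\bA_{K,f}^\times/K^\times\bA_f^\times U_m,
\]
where $U_m$ is the group of unit id\`eles congruent to $1$ modulo $\fn Q^m$. Restriction to the cosets $\SL_2(\bA)d_h$ identifies $\cC_m$ with a direct sum, over $h\in\cH_m$, of modules $S_{k+1}(\fn Q^m)$. The representatives $h$ may be taken from a fixed finite set prime to $p$, up to units at $Q$.

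The group $\Delta$ acts through $h\mapsto d_h$. Its quotient $\Delta/\Delta_F$ acts freely on $\cH_m$. To see this, apply $h\mapsto h/\bar h$, and note that no non-trivial root of unity is congruent to $1$ modulo $4$. Lemma~\ref{lem:geom}(ii) now shows that $\cC_m$ is cohomologically trivial for $\Delta$ when $k$ is large. The integral over $\bG$ is an average over $\cH_m$ of integrals over $\SL_2$. So by Proposition~\ref{prop:integral}, the $\bG(F_Q)$-invariant pairing
\[
\langle f,\phi\rangle=p^C\,|\Delta|\,\Pi^{2k}\int f\,\bar\theta_\phi
\]
is integral at level $m$ for large $k$. Here $\phi$ varies only at the primes above $Q$.

To treat all $m$ at once, replace $\cO[G]$ and each $\cC_m\otimes\cO[G]$ by the corresponding sequences indexed by $k$, modulo those which eventually vanish. Call the resulting coefficient ring $\Lambda$, and let $P$ be the inverse limit over $m$ of the resulting modules. The transition maps are split surjections, so $P$ is cohomologically trivial for $\Delta$. It pairs into $\Lambda$ with the module $W$ of $\Lambda$-valued Schwartz functions on $K_Q=K_\fQ\times K_{\bar\fQ}$.

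Let $h\in K_Q^\times$ act on $P$ by $|h\bar h|\lambda(h)^{-1}d_h$, and on $W$ by $\phi\mapsto\lambda(h)\phi(h\,\cdot)$. The pairing is still invariant. The module $P$ is still cohomologically trivial, because each $\cC_m$ is torsion-free. By \eqref{eq:eigen}, the element $x=(Y_m(g)\lambda(h))_m$ of $P$ is fixed by $K_Q^\times$. So $x$ is the norm of a unique element $\tilde x$ of the coinvariants $P_\Delta$. This element is fixed by $K_Q^\times$, and
\[
\langle\tilde x,\phi_\fQ\rangle=p^C\,\mathscr P(Y_1).
\]
This finishes the proof if $r=0$.

For $r\geq1$, write $\Delta=\Delta'\times\Delta''$ according to $\fQ$ and $\bar\fQ$. Let $T=\Delta'\times\bZ^r\subset K_\fQ^\times$ be generated by $\Delta'$ and uniformizers. By cohomological triviality,
\[
H_r(T,P_{\Delta''})=H_r(\bZ^r,P_\Delta)=(P_\Delta)^{\bZ^r}.
\]
Thus $\tilde x$ defines a homology class of $T$. Extend the cocycle $z$ of \S\ref{subsec:spiess} by the characteristic function of the integers at $\bar\fQ$, so that it has values in $W^{\Delta''}$. It is inflated from $\bZ^r$, so its pairing with our homology class is $\pm\langle\tilde x,\phi_\fQ\rangle$. By Lemma~\ref{lem:spiess}(i), this pairing lies in $J^r\Lambda$.
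\end{proof}

\section{Factorization of Katz' $p$-adic $L$-function}
We first compare Propositions~\ref{prop:family} and \ref{prop:cusp}, which gives the factorization up to a constant. We then determine the constant.

\subsection{Products of Eisenstein series}
Let $\alpha$ be a Hecke character of $F$ with $\alpha_\infty(x)=\prod_\sigma x_\sigma^m$, where $m\geq3$. For a Schwartz function $\phi$ on $\bA_f^2$, put
\[
f(g)=j(g_\infty,i)^{-m}\int_{\bA_f^\times}\phi((0,t)g_f)\,\alpha(t)\,d^\times t,\qquad E(\alpha,\phi)(g)=\sum_{\gamma\in B(F)\backslash\GL_2(F)}f(\gamma g).
\]
This Eisenstein series has weight $m$, central character $\alpha^{-1}$ and constant term $f$. Its Whittaker function at $\diag(y,1)$, for $y_\infty$ totally positive, is
\begin{equation}\label{eq:whit}
\frac{(-2\pi i)^{md}}{D_F^{1/2}\,\Gamma(m)^d}\,N(\sd)^{1-m}\,\psi_\infty(iy)\int_{\bA_f^\times}\phi'(y/t,t)\,\alpha^{-1}(t)|t|\,d^\times t,
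\end{equation}
where $\phi'(a,t)=\int\phi(a,b)\psi(-bt)\,db$. In this subsection we allow level at $p$. We write $N(\fa)$ and $\bar N(\fa)$ for the upper and lower unipotent groups with entries in $\fa$.

Fix a finite set $S$ of primes of $F$ not dividing $p$, containing all such primes at which $K/F$ or $\psi$ is ramified. Let $\chi_1,\chi_2$ be characters of the form $\chi_0|\cdot|^{-2}$, where $\chi_0$ is even of finite order, unramified outside $S$ and $p$, and ramified at every $\fp\mid p$. Fix a prime $\fc\notin S$ not dividing $p$.

Let $(\fQ,\mu)$ and $\lambda=\lambda_k\mu$ be as in \S\ref{subsec:cusp}, with $Q$ avoiding a sufficiently large fixed finite set. Put
\[
A_i=\cL_\Sigma^{S\cup Q}(\lambda\chi_{i,K}),\qquad B_i=\check\cL_F^{S\cup Q}(\lambda|_F\,\chi_i)\,\cL_F^{S\cup Q}(\chi_i\epsilon),\qquad\mathsf s=\prod_{i=1,2}\bigl(1-(\lambda|_F\,\chi_i)(\fc)\bigr).
\]

\begin{proposition}\label{prop:key}
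Suppose that $\chi_1(q)=\chi_2(q)$ for all $q\in Q$. Then, for large $k$,
\[
\Theta_k^\fQ(\mu)\cdot\mathsf s\,(u_1A_1B_2-u_2A_2B_1)\in p^{-C}J^r.
\]
Here $u_i$ is the value of $\lambda$ on a fixed ideal supported on $\bar\Sigma_p$, and $C$ does not depend on $\fQ$, $\mu$ or $k$.
\end{proposition}
\begin{proof}
In this proof, ``bounded'' means that denominators are bounded independently of $\fQ$, $\mu$, $k$ and $m$. Let $\chi$ be one of the $\chi_i$. Let $\ff$ be the ideal whose $p$-part is that of the conductor of $\chi$, whose $Q$-part is $Q$, and whose $S$-part is sufficiently divisible and the same for both characters.

\emph{Step 1: two Eisenstein series.} Away from $\ff$ we use the characteristic function of $\cO_v^2$. Put $\alpha=\lambda|_F\,\chi$, of weight $k-2$, and
\[
E=e_{k-2}(\alpha)E(\alpha,\phi),\qquad\phi_v(a,b)=1_{\ff_v}(a)\,\alpha^{-1}(b)1_{\cO_v^\times}(b)\quad(v\mid\ff).
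\]
Its constant term $f$ satisfies $f(1)=\check\cL_F^{S\cup Q}(\alpha)$. For $v\mid\ff$, the section $f_v$ is supported on $B\bar N(\ff_v)$ and right invariant under $\bar N(\ff_v)$.

Every translate of $\phi_p$ by an integral invertible matrix is periodic under $\ff_p$. So the integral in \eqref{eq:whit} lies in $N\ff_p^{-k}\cO[G]$ up to a bounded factor. This power, and the first factors of \eqref{eq:whit}, are cancelled by $e_{k-2}(\alpha)$. Hence all translates of $(1-\alpha(\fc))E$ under $\GL_2(\cO_F\otimes\bZ_p)\times\GL_2(\bA_f^p)$ have bounded Fourier coefficients.

Next put $\alpha'=(\chi\epsilon)^{-1}|\cdot|$, of weight $3$. For $v\mid\ff$, choose the Schwartz function whose partial Fourier transform is $1_{\cO_v}(a)\,\alpha'(t)1_{\cO_v^\times}(t)$. Let $E'$ be the resulting series, divided by the constant in front of \eqref{eq:whit}. This is the classical Eisenstein series with coefficients
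\[
\sum_{\fa\mid\mathfrak m,\ (\fa,\ff)=1}\chi\epsilon(\fa),
\]
and its constant term $f'$ satisfies $f'(1)=2^{-d}\cL_F^{S\cup Q}(\chi\epsilon)$. At $v\mid\ff$, it is invariant under $\bar N(\ff_v)$, and its Whittaker function at $\diag(y,1)$ is $1_{\cO_v}(y)$. It is an integral combination of translates of a form independent of $Q$. So its translates are bounded as well.

\emph{Step 2: a distribution vector.} Let $\varpi\in F_Q$ generate $Q$, and put $a_m=\diag(\varpi^m,1)$. Define
\[
X_m=N(Q)^m\,\mathrm{Tr}\bigl(a_{1-m}E\cdot a_mE'\bigr),
\]
where $\mathrm{Tr}$ is the trace from $K_0(\ff_p)$ to $\GL_2(\cO_F\otimes\bZ_p)$. This makes sense because $\alpha\alpha'=\lambda|_F\,\epsilon|\cdot|$ is unramified at $p$.

The Whittaker function of $E'$ shows that the average of $a_{m+1}E'$ over $N(Q^m)$ is $a_mE'$. The support of $f$ shows that the average of $a_{-m}E$ over $\bar N(Q^m)$ is $N(Q)^{-1}a_{1-m}E$. In each case the other factor is invariant under the group in question. By the Iwahori decomposition, $X=(X_m)$ is a distribution vector. The same averaging relations, applied at one prime $q$, give $\diag(\varpi_q,1)X=Nq\cdot X$. Also $\diag(u,1)$ fixes $X$ for every unit $u$. Thus $X$ satisfies \eqref{eq:eigen}.

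\emph{Step 3: cancelling the constant terms.} Write $X^{(i)}$ for the vector attached to $\chi_i$. The constant term of $X_m^{(i)}$ is $2^{-d}B_i$ times a product of local sections, all induced from the character $\alpha\alpha'$. These sections do not depend on $i$:
\begin{itemize}
\item at $p$ and outside $\ff$ they are the normalized spherical sections;
\item at $v\in S$ they are supported on $B\bar N(\ff_v)$ and equal to $1$ on $\bar N(\ff_v)$;
\item at $q\in Q$ they depend on $\chi_i$ only through $\chi_i(q)$.
\end{itemize}
So $Y=\mathsf s\,(B_2X^{(1)}-B_1X^{(2)})$ is a distribution vector of bounded cusp forms. Proposition~\ref{prop:cusp} gives $\mathscr P(Y_1)\in p^{-C}J^r$.

\emph{Step 4: the Rankin--Selberg integral.} The function $\phi_\fQ$ is invariant under $N(\cO_Q)$ and $\bar N(Q)$. So in $\mathscr P(X_1)$ we may replace $a_1E'$ by $E'$. Integrating $\lambda(h)\bar\theta_{\phi_\fQ}(g,h)$ over the norm-one torus gives a cusp form. Its Whittaker function at $\diag(y,1)$, for the character $\psi^{-1}$, is
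\[
N(y_\infty)^{k+1}\psi_\infty(iy)\cdot|y_f|\int_{h\bar h=y_f}\phi_\fQ(h)\lambda(h)\,dh.
\]
Unfold $E$. The integral becomes $f(1)$ times a product of local integrals, which we now list.
\begin{itemize}
\item The real places contribute $\Gamma(k)^dN(\sd)^k(4\pi)^{-kd}$.
\item At $v\mid\ff$, all three functions are invariant under $\bar N(\ff_v)$. The local integral is $[\GL_2(\cO_v):K_0(\ff_v)]^{-1}$ times the Tate integral $\int\phi_{\fQ,v}(h)\lambda(h)d^\times h$. The Tate integral is the factor of $L^\fQ(\lambda)$ above $v$. The index is cancelled by the trace if $v\mid p$, is a $p$-adic unit if $v\in Q$, and is a constant independent of $i$ if $v\in S$.
\item By Rankin's identity, the remaining primes contribute $L^\ff(\lambda)L^\ff(\lambda\chi_K)/L^\ff(\alpha)$.
\end{itemize}
Up to a fixed non-zero constant and a unit, both independent of $i$, we find that
\[
\mathscr P(X_1)=\Theta_k^\fQ(\mu)\cdot\Pi^k\,e_{k-2}(\alpha)\,L^\ff(\lambda\chi_K).
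\]
At $p$, the characters $\alpha$ and $(\lambda\chi_K)|_{K_\Sigma^\times}$ are ramified, and they differ by the unramified components of $\lambda$ at $\bar\Sigma_p$. So their $\gamma$-factors differ by a factor $u_i$ as in the statement. By \eqref{eq:katz}, the right side is $2^{-d}\Theta_k^\fQ(\mu)u_iA_i$. The proposition now follows from Step 3.
\end{proof}

\subsection{Factorization up to a constant}

\begin{theorem}\label{thm:constant}
There is a constant $c(K,\Sigma)\in\bC_p$ such that, as functions of the even $p$-adic character $\chi$ of $F$,
\[
\cL_\Sigma(\chi_K)=c(K,\Sigma)\,\check\cL_F(\chi)\,\cL_F(\chi\epsilon).
\]
\end{theorem}
\begin{proof}
Fix $S$ as above and consider even characters unramified outside $S$ and $p$. Put $A(\chi)=\cL^S_\Sigma(\chi_K)$ and $B(\chi)=\check\cL_F^S(\chi)\cL_F^S(\chi\epsilon)$. The function $B$ is non-zero on every component, and $A/B$ is unchanged if Euler factors are restored. Since $S$ may be arbitrarily large, it suffices to show that $A/B$ is constant.

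Let $\chi_1,\chi_2$ be as in Proposition~\ref{prop:key}. If $\delta>0$, assume in addition that $\chi_1(g)=\chi_2(g)\neq1$ for some $g\in G_{K(\mu_{p^\infty})}$. We claim that
\begin{equation}\label{eq:cross}
A(\chi_1)B(\chi_2)-A(\chi_2)B(\chi_1)=0.
\end{equation}

Suppose first that $\delta=0$. Apply Theorem~\ref{thm:cnf} to a single prime $\fq$ and $\mu=1$. The regulator is non-zero, because $\pi_\fq^\Sigma$ is a $p$-adic unit which is not a root of unity. So $(1-\lambda_k(\fq))\Theta_k^\emptyset(1)$ has a non-zero limit, and $|\Theta_k^\emptyset(1)|_p\to\infty$. Proposition~\ref{prop:key} with $r=0$ now gives \eqref{eq:cross}, since $\chi_i(\fc)\ne1$.

Suppose next that $\delta>0$. Take the family of Proposition~\ref{prop:family} for $g$ and for the field $H$ cut out by the finite order parts of $\chi_{1,K}$ and $\chi_{2,K}$. For large $k$ we have $J\subset I+p^n\cO[G_n]$. So the limit of the product in Proposition~\ref{prop:key} vanishes to order at least $r$. Its first factor vanishes to order exactly $r-1$. Its second factor has bounded denominators, and therefore has a limit with constant term zero. That constant term is the left side of \eqref{eq:cross}, multiplied by
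\[
(1-\chi_1(g))^{4r}\,(1-\chi_1(\fc))(1-\chi_2(\fc))\ne0.
\]
The first factor here comes from the Euler factors at $Q$. This proves the claim.

Now fix an even character $\xi$ of finite order, and put $D(\chi)=A(\chi)B(\chi\xi)-A(\chi\xi)B(\chi)$. For each $\fp\mid p$, choose an element $g_\fp$ of inertia at $\fp$ which has infinite order in the ray class Galois group and is killed by $\xi$. If $\delta>0$, choose also $g\in G_{K(\mu_{p^\infty})}$ with these last two properties. Such a $g$ exists precisely because $\delta>0$.

Multiply $D(\chi)$ by all the $1-\chi(g_\fp)$, and by $1-\chi(g)$ if $\delta>0$. By \eqref{eq:cross}, the product vanishes at every even finite order twist of $|\cdot|^{-2}$, and hence identically. Our multipliers are not zero divisors, so $D=0$. Thus $A/B$ is invariant under all even twists of finite order. These twists are Zariski dense, so $A/B$ is constant.
\end{proof}

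\subsection{Independence of the CM field}

\begin{proposition}\label{prop:indep}
For $K\not\subset F(\mu_p)$, the constant $c(K,\Sigma)$ is non-zero and depends only on $F$.
\end{proposition}
\begin{proof}
Let $(K_1,\Sigma_1)$ and $(K_2,\Sigma_2)$ be two such pairs. Choose a totally real quadratic extension $F'/F$, with character $\chi$, in which every $\fp\mid p$ is inert. We require it to ramify at some prime which is unramified in $K_1K_2(\mu_{p^\infty})/F$. Neither $K_1$ nor $K_2$ lies in $F'(\mu_{p^\infty})$. So some element of $G_{F'(\mu_{p^\infty})}$ is non-trivial on both.

For $a=1,2$, take a family $(\fQ_a,\mu_a)$ for $K_a$ as in Proposition~\ref{prop:family}, consisting of primes inert in $K_aF'$. We suppress the index $n$, and choose disjoint sets of residue characteristics for the two families.

We need further primes, in case the $\chi$-part of the $p$-adic regulator of $F'$ vanishes. The kernel $\mathcal N'$ and the cokernel $\mathfrak X'$ of
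\[
\log_p:(\cO_{F'}^\times\otimes\bQ_p)^\chi\longrightarrow(F'\otimes\bQ_p)^\chi
\]
have the same dimension $\delta'$. Statement \eqref{eq:open} applies to $F'$ and $\mathfrak X'$, since $F'(\mu_{p^\infty})$ is abelian over $F$. As $p$ is odd, we can choose $g_1,\dots,g_{\delta'}\in G_{F'(\mu_{p^\infty})}$, each non-trivial on both $K_1$ and $K_2$, such that:
\begin{itemize}
\item the $x(g_i)$ form a basis of $\mathfrak X'$;
\item the $\ell(g_i)$ vanish on $\cO_F^\times$ and restrict to a basis of the dual of $\mathcal N'$.
\end{itemize}
For each $n$, let $Q'$ consist of $\delta'$ primes of $F$ whose Frobenius elements approximate the $g_i$, as in the proof of Proposition~\ref{prop:family}. These primes split in $F'$ and are inert in each $K_a$. We may modify the $g_i$ by inertia elements at the primes below $\fQ_1$ and $\fQ_2$. By Proposition~\ref{prop:family}(ii), we can thus arrange that $\mu_a(q)$ generates a subgroup of bounded index in $\bZ/p^n$, for all $q\in Q'$ and $a=1,2$.

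The sum of the $p^n$-th power residue symbols at $Q'$ is trivial on $\cO_F^\times$. After multiplication by $h_F$, it extends to a character $\nu$ of $F$ with values in $\bZ/p^n$, unramified outside $Q'$. Let $\cR^\chi$ be the analogue of $\cR$ for the $\chi$-part of the $Q'$-units of $F'$, with one column for each real place of $F$ and each $q\in Q'$. Let $L^*$ be the leading coefficient of $L^{Q'}(s,\chi)$ at $s=0$, and let $y$ be the variable attached to $\nu$. The block triangular argument in Proposition~\ref{prop:family} shows that the limit of $L^*\cR^\chi$ has leading term $\rho\,y^{\delta'}$, with $\rho\ne0$.

Now let $K=K_a$ and $M=KF'$. Consider the two-variable family $\fQ=\fQ_a\cup Q'$, $\mu=\mu_a\cdot\nu_K$, and its base change to $M$. We choose $\fq_1\in\fQ_a$. The period of $M$ is $\Omega^2$, so that
\[
\Theta_{M,k}^\fQ(\mu_M)=(N\ff_\chi)^{k-1/2}\,\Theta_k^\fQ(\mu)\,\Theta_k^\fQ(\chi_K\mu).
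\]
The last factor has bounded denominators by \eqref{eq:improved}, because $\chi(\fp)=-1$. The limit of $\Theta_k^\fQ(\mu)$ vanishes to order exactly $|\fQ|-1$. Indeed, at $y=0$ it is the limit of $\prod_{q\in Q'}(1-\mu_a(q))\cdot\Theta_k^{\fQ_a}(\mu_a)$.

Apply Corollary~\ref{cor:cnf} to $M$ and to $K$. The quotient $\cR$ for $M$ factors according to the two eigenspaces of $\Gal(M/K)$. The invariant part gives $\cR$ for $K$. The other part is, rationally, the $\chi$-part of the $Q'$-units of $F'$. This is because $\fQ_a$ is inert in $M$, and $\chi\epsilon$ is non-trivial at every real place and every $q\in Q'$. So this part gives $\cR^\chi$. Moreover,
\[
\zeta^*_{M,\fQ}=\zeta^*_{K,\fQ}\cdot2^{\delta+1+\delta'}L^*\,L(\chi\epsilon).
\]
Divide the leading forms, and then set the variable of $\mu_a$ equal to zero. Using \eqref{eq:improved}, we obtain
\[
\lim_n\cL_\Sigma^{Q'}((\chi\nu)_K)=C'\rho\,L(\chi\epsilon)\,y^{\delta'}+O(y^{\delta'+1}).
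\]
The constant $C'\neq0$ is the same for $a=1$ and $a=2$, since the signs in Corollary~\ref{cor:cnf} depend only on degrees and on numbers of primes.

Finally, $\cL_F^{Q'}(\chi\nu\epsilon)$ is integral, and its augmentation is $2^{\delta'+\#\{\fp\mid p\}}L(\chi\epsilon)\ne0$. With $\epsilon_a$ the character of $K_a/F$, Theorem~\ref{thm:constant} gives
\[
c(K_2,\Sigma_2)\,\cL^{Q'}_{\Sigma_1}((\chi\nu)_{K_1})\,\cL_F^{Q'}(\chi\nu\epsilon_2)=c(K_1,\Sigma_1)\,\cL^{Q'}_{\Sigma_2}((\chi\nu)_{K_2})\,\cL_F^{Q'}(\chi\nu\epsilon_1).
\]
Comparing coefficients of $y^{\delta'}$ in the limit shows that the two constants agree. They are non-zero because $\rho\neq0$.
\end{proof}

\subsection{The value of the constant}
We write $c(F)$ for the constant of Proposition~\ref{prop:indep}.

\begin{theorem}\label{thm:main}
We have $c(F)=1$. That is, if $K\not\subset F(\mu_p)$, then
\[
\cL_\Sigma(\chi_K)=\varepsilon^{(p)}(\chi)\,\cL_F(\chi^{-1}|\cdot|)\,\cL_F(\chi\epsilon)
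\]
as meromorphic functions of the even $p$-adic character $\chi$ of $F$.
\end{theorem}
\begin{proof}
Let $\widetilde F$ be the Galois closure of $F$. Choose an imaginary quadratic field $K_0$ in which $p$ splits, and which is ramified at a prime not dividing $pD_{\widetilde F}$. For a totally real field $F_1$, give $K_1=K_0F_1$ the CM type and the characters $\lambda_k$ induced from $K_0$. Its period $\Pi$ is then $\Pi_0^{[F_1:\bQ]}$, where $\Pi_0$ is that of $K_0$. If $F_1\subset\widetilde F$, then $K_1\not\subset F_1(\mu_p)$.

Let $\chi$ be an even character of finite order of such a subfield $F_1$, and let $j\leq0$ be even. The quotient of the $\gamma$-factors of $\lambda_k\chi_{K_1}|\cdot|^j$ at $\Sigma_p$ by those of $\chi|\cdot|^{k+j}$ tends to $1$. Hence
\begin{equation}\label{eq:limit}
c(F_1)=\lim_k\ (2\Pi_0^k)^{[F_1:\bQ]}\,\frac{L^{\{p\}}(\lambda_k\chi_{K_1}|\cdot|^j)}{L^{\{p\}}(\chi|\cdot|^{k+j})\,L^{\{p\}}(\chi\epsilon|\cdot|^j)},
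\end{equation}
provided that $\check\cL_{F_1}(\chi|\cdot|^j)\cL_{F_1}(\chi\epsilon|\cdot|^j)$ has finite non-zero factors. This excludes only finitely many $j$.

The expression under the limit is a multiplicative function of the representation $\Ind_{F_1}^\bQ\chi$, by the usual Artin formalism. By Deligne's form of Brauer's theorem \cite[Proposition 1.5]{Deligne}, the virtual representation $\Ind_F^\bQ1-d\cdot1$ of $\Gal(\widetilde F/\bQ)$ is an integral combination of terms $\Ind_{F_1}^\bQ(\chi-1)$. Each such term contributes $c(F_1)/c(F_1)=1$. Therefore $c(F)=c(\bQ)^d$.

That $c(\bQ)=1$ is Gross' theorem. We verify it in our normalization by Serre's method \cite{Serre}; formula \eqref{eq:residue} below also appears in \cite{BH}. Let $F_1$ be $\bQ$ or a real quadratic field. Up to a unit tending to $1$, the contribution of each ideal class to $[\cO_{K_1}^\times:\cO_{F_1}^\times]L(\lambda_k)$ is the value at $z$ of an Eisenstein series of weight $k$ and level prime to $p$. The constant term of this series is a partial zeta value of $F_1$, again up to such a unit. The $p$-adic zeta function of $F_1$ has a pole. So the quotient of the series by $\zeta_{F_1}(k)$ tends $p$-adically to the constant $1/h_{F_1}$. By \eqref{eq:cmvalue} and the class number formula,
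\begin{equation}\label{eq:residue}
\lim_k\frac{\Pi^kL(\lambda_k)}{\zeta_{F_1}(k)}=\frac{h_{K_1}}{h_{F_1}[\cO_{K_1}^\times:\cO_{F_1}^\times]}=2^{1-[F_1:\bQ]}L(\epsilon_{K_1/F_1}).
\end{equation}
Choose a real quadratic field, with character $\chi$, in which $p$ is inert. Dividing \eqref{eq:residue} for this field by \eqref{eq:residue} for $\bQ$ gives
\[
\lim_k2\Pi_0^k\,L(\lambda_k\chi_{K_0})/L(\chi|\cdot|^k)=L(\chi\epsilon).
\]
Since $L_p(1,\chi)\ne0$, we may use \eqref{eq:limit} with $F_1=\bQ$ and $j=0$. The Euler factors at $p$ cancel in the limit, and we obtain $c(\bQ)=1$. The displayed identity in the theorem now follows from Theorem~\ref{thm:constant} and \eqref{eq:fe}.
\end{proof}

Theorem~\ref{thm:intro} is the restriction of Theorem~\ref{thm:main} to the characters $\chi\langle N\rangle^{-s}$.

\end{document}
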